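\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{ques*}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem*}{Remark}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Lk}{Lk}

\title{A Kan--Thurston theorem for finitely presented simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20E32, 20J05, 20F65, 57M07}
\keywords{Simple groups, Thompson groups, group homology, plus construction, Rips construction}

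\begin{document}

\begin{abstract}
We prove that every finite simply connected complex has the homology of a finitely presented simple group. More generally, every perfect group of type $F_3$ has the same plus construction as a finitely presented simple group. Our examples are Thompson-like groups of piecewise rigid automorphisms of a densely branching tree. We show that their homology is that of a local group at a single branch point, and we prescribe this local group by means of labelled Thompson groups and an acyclic Rips construction.
\end{abstract}

\maketitle

\section*{Introduction}

Thompson's groups and their relatives are the main source of infinite finitely presented simple groups, and much work has gone into computing their homology. Ghys and Sergiescu \cite{GS87} described the homology of $T$ in terms of the free loop space of $S^3$. Szymik and Wahl \cite{SW19} proved homological stability for the Higman--Thompson groups and used it to show that $V$ is acyclic. Skipper and Wu \cite{SW21} extended the stability theorem to the ribbon Higman--Thompson groups, which they realized as groups of asymptotically rigid homeomorphisms. Li \cite{Li25} then showed that a large class of topological full groups, and their commutator subgroups, have the homology of infinite loop spaces. From his work Palmer and Wu \cite{PW25} deduced that labelled Thompson groups and twisted Brin--Thompson groups are acyclic. The answers found in this way are quite restricted. For instance, no infinite loop space has the homology of $S^2$ or $\mathbb{C}P^2$.

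For groups in general there is no restriction at all. Kan and Thurston \cite{KT76} proved that every connected complex has the homology of a group, and for a finite complex the group can be chosen to have a finite classifying space \cite{BDH80,Mau81}. Among finitely generated simple groups, Fournier-Facio and Sun \cite{FS25} control the homology in degrees at least $3$ by passing to a limit of small cancellation quotients, a procedure which does not produce finite presentations. Recently Ben-Bassat \cite{BB26} realized every finite simply connected complex as the classifying space of a finite monoid. This leaves the following question.

\begin{ques*}
What can the homology of a finitely presented simple group be?
\end{ques*}

The first homology of an infinite simple group vanishes. We show that, for finite complexes, this is the only obstruction.

\begin{thm*}[\ref{thm-main}]
For every perfect group $Q$ of type $F_3$ there is an infinite finitely presented simple group $G$ with $BG^+\simeq BQ^+$. In particular, for every finite simply connected CW complex $X$ there are a finitely presented simple group $G$ and a map $BG\to X$ inducing an isomorphism on integral homology.
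\end{thm*}

We apply this to wedges of Moore spaces, to manifolds, and to the asymptotic mapping class group of the blooming Cantor tree surface. The last group is of type $F_\infty$ and has the stable homology of mapping class groups \cite{ABF21}, so it is perfect.

\begin{cor*}
There are finitely presented simple groups with any one of the following:
\begin{enumerate}
\item arbitrarily prescribed finitely generated groups $H_2,\dots,H_n$ and no homology above degree $n$, for example the homology of $S^n$ for any $n\geq2$;
\item the integral cohomology ring of a given closed simply connected smooth manifold;
\item the stable integral homology of the mapping class groups of surfaces.
\end{enumerate}
\end{cor*}

The proof begins, as in \cite{SW21}, with a geometric model made of maps that are rigid away from a finite set. In place of a surface we use a tree which branches infinitely at a dense set of points. The behaviour allowed at a branch point is specified by a group $\Lambda$, which together with some further structure forms a \emph{local datum} (Definition \ref{defn-datum}). The resulting group has the same homology as $\Lambda$.

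\begin{thm*}[\ref{thm-homology}, \ref{thm-fp}, \ref{thm-simple}]
The group $\Lambda$ of a local datum embeds in a finitely presented simple group $G$, and the inclusion induces an isomorphism on integral homology.
\end{thm*}

The reason is that every finite tree with more than one vertex has a leaf. The axioms make the contribution of a leaf vanish homologically, so that only a single branch point remains. To find a local datum with the homology of $Q$, we use a labelled Thompson group whose labels lie in the group $A$ of the next theorem.

\begin{thm*}[\ref{thm-rips}]
Every finitely presented perfect group is the quotient of an acyclic, virtually compact special group $A$ by a finitely generated normal subgroup.
\end{thm*}

\begin{rem*}
\begin{enumerate}
\item Nothing is assumed about the word problem in $Q$. The group $Q$ occurs as a quotient of a subgroup of $G$ and need not embed in $G$.
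\item The hypothesis $F_3$ is used only in Proposition \ref{prop-H}. We do not know whether finite presentability of $Q$ is enough, nor whether $G$ can be chosen of type $F_\infty$ when $Q$ is.
\end{enumerate}
\end{rem*}

Several earlier ideas enter the construction. Duchesne, Monod and Wesolek \cite{DMW19} introduced uncountable groups of dendrite homeomorphisms with prescribed local action. Thompson-like groups of dendrites appear in the work of Belk--Forrest \cite{BF19} and Tarocchi \cite{Tar23}. Allowing extra germs at finitely many points is the theme of \cite{BHM24}, and the pushout in the proof of Theorem \ref{thm-homology} is in the spirit of Greenberg \cite{Gre87}. Our poset and its filtration follow Brown \cite{Bro87} and Stein \cite{Ste92}, and Theorem \ref{thm-rips} refines the construction of Rips \cite{Rip82}.

\subsection*{Outline of paper}
Section \ref{sec-tools} collects the tools we need. In Section \ref{sec-local} we prove the acyclic Rips construction and build local data with prescribed homology. Section \ref{sec-model} constructs the group $G$ of a local datum and a contractible complex on which it acts. In Section \ref{sec-main} we compute the homology of $G$, prove that $G$ is finitely presented and simple, and deduce the main theorem.

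\subsection*{Notation and convention}
Homology has integer coefficients unless others are displayed. A \emph{homology isomorphism} is a map inducing an isomorphism on homology in all degrees, and a group is \emph{acyclic} if it has the homology of a point. A group is of type $F_n$ if it has a classifying space with finite $n$-skeleton. Maps are composed from right to left, and $[a,b]=aba^{-1}b^{-1}$. We write $|\CP|$ for the order complex of a poset $\CP$.

\section{Tools}\label{sec-tools}

\subsection{Acyclic groups}
Directed unions and direct sums of acyclic groups are acyclic. By the Lyndon--Hochschild--Serre spectral sequence, a surjection with acyclic kernel is a homology isomorphism. We use these facts without comment. If $N$ is acyclic and $I\subset\BZ N$ is the augmentation ideal, then
\begin{equation}\label{eq-aug}
H_i(N;I)\cong H_{i+1}(N)=0\qquad\text{for all }i\geq0.
\end{equation}

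Let $\CC=\{0,1\}^{\mathbb N}$, and let $[u]\subset\CC$ be the set of sequences beginning with the finite word $u$. Thompson's group $V$ consists of the homeomorphisms of $\CC$ that are locally prefix replacements $u\eta\mapsto v\eta$. It is finitely presented \cite{CFP96}. Any nonempty clopen set can be identified with $\CC$ by finitely many prefix replacements. Hence $V$ is transitive on the ordered partitions of $\CC$ into a given number of nonempty clopen sets, and the stabilizer of $[0]$ is $V\times V$.

For a group $M$, let $C(\CC,M)$ be the group of locally constant functions $\CC\to M$. The \emph{labelled Thompson group} is $V(M)=C(\CC,M)\rtimes V$, with product
\begin{equation}\label{eq-product}
(\varphi,g)(\varphi',g')=\big(\varphi\cdot(\varphi'\circ g^{-1}),\,gg'\big).
\end{equation}
It is generated by $V$ and the copy of $M$ supported on $[0]$, so it is finitely generated if $M$ is.

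\begin{thm}[\cite{PW25}]\label{thm-PW}
The group $V(M)$ is acyclic for every group $M$.
\end{thm}

\subsection{Finite presentations}
The following is the 1-2-3 theorem, with the fibre product written as a semidirect product.

\begin{thm}[\cite{BBMS00}]\label{thm-123}
Let $1\to M\to B\to Q\to1$ be exact, with $M$ finitely generated, $B$ finitely presented and $Q$ of type $F_3$. Then $M\rtimes B$, formed using the conjugation action, is finitely presented.
\end{thm}

We also need a twisted form of Cornulier's criterion for wreath products \cite{Cor06}.

\begin{lem}\label{lem-wreath}
Let $H$ be a finitely presented group acting $2$-transitively on a set $\Omega$ with finitely generated point stabilizers. Suppose $H$ acts on a direct sum $\bigoplus_{\omega\in\Omega}A_\omega$ of finitely presented groups, with $hA_\omega=A_{h\omega}$. Then the semidirect product is finitely presented.
\end{lem}

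\begin{proof}
Fix $\omega$. To presentations of $H$ and $A_\omega$, add the relations describing how the generators of $H_\omega$ act on the generators of $A_\omega$. This presents the semidirect product of $H$ with the free product of all the groups $A_{\omega'}$. Now fix $g\notin H_\omega$, and make the generators of $A_\omega$ commute with those of $gA_\omega g^{-1}$. By $2$-transitivity, any two distinct factors then commute.
\end{proof}

\subsection{Small cancellation over free products}
We refer to \cite[Chapter V.9]{LS77} for the condition $C'(1/6)$ over a free product, in which length is counted in syllables. The class of virtually compact special groups contains the finitely generated free groups and is closed under direct products. Each of its members embeds in $\GL_m(\BZ)$ for some $m$ \cite{HW08}.

\begin{thm}\label{thm-sc}
Let $E$ be the free product of two torsion-free virtually compact special groups. Let $r_1,\dots,r_q\in E$ be cyclically reduced and not proper powers, with $r_1^{\pm1},\dots,r_q^{\pm1}$ pairwise nonconjugate. Suppose their symmetrization satisfies $C'(1/6)$, and put $A=E/\langle\!\langle r_1,\dots,r_q\rangle\!\rangle$. Then:
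\begin{enumerate}
\item $A$ is virtually compact special;
\item attaching $2$-cells to a $K(E,1)$ along $r_1,\dots,r_q$ gives a $K(A,1)$.
\end{enumerate}
\end{thm}

Part (1) is due to Oreg\'on-Reyes \cite{OR23}, building on \cite{Ago13,MS17}. Part (2) is the asphericity of small cancellation products \cite{CH82}; see also the $C'(1/6)$ polygonal complex of \cite[Section 2]{MS17}. We use the theorem in the following form.

\begin{lem}\label{lem-pad}
Let $E=E_0*\langle a\rangle$, where $a$ has infinite order and $E_0$ is torsion-free and virtually compact special, and let $1\neq z\in E_0$. Suppose that $H_i(E)=0$ for $i\geq2$ and that $H_1(E)$ is free abelian on the classes of $w_1,\dots,w_q\in E$. Then there are $v_1,\dots,v_q\in\langle z,a\rangle$ such that $E/\langle\!\langle w_1v_1,\dots,w_qv_q\rangle\!\rangle$ is torsion-free, acyclic and virtually compact special.
\end{lem}

\begin{proof}
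For a large integer $k$, put $v_j=\prod_{e=jk+1}^{jk+k}[z,a^e]$, a word of $4k$ syllables. The cyclically reduced form of $w_jv_j$ agrees with $v_j$ outside a segment whose length is bounded independently of $k$. A subword $a^ez^{\pm1}a^{e'}$ of $v_j^{\pm1}$ determines $j$, the sign and its own position. A long enough common initial segment of two symmetrized relators contains such a subword in the unchanged part of both, and then the two relators coincide. So pieces have length bounded independently of $k$. The same observation excludes proper powers and conjugacies among the relators and their inverses.

Thus Theorem \ref{thm-sc} applies for large $k$. Since $v_j$ is a product of commutators, the $2$-cells are attached along a basis of $H_1(E)$, and the quotient is acyclic. It is torsion-free because it has a finite-dimensional classifying space.
\end{proof}

\section{Local groups with prescribed homology}\label{sec-local}

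\subsection{An acyclic Rips construction}
The usual Rips construction has many more relators than generators, and so creates second homology. We compensate with extra free generators. These commute with an acyclic group mapping onto $Q$, so no further relators are needed to normalize them.

\begin{thm}\label{thm-rips}
For every finitely presented perfect group $Q$ there is an exact sequence $1\to K\to A\xrightarrow{\pi}Q\to1$ in which $K$ is finitely generated and $A$ is acyclic and virtually compact special.
\end{thm}

\begin{proof}
Let $x_1,\dots,x_n$ generate $Q$. Choose words $c_i$ in the commutator subgroup of the free group on these letters with $x_i=c_i$ in $Q$. Apply Lemma \ref{lem-pad} to the free group $E_0$ on $x_1,\dots,x_n,z$ and to the elements $x_1c_1^{-1},\dots,x_nc_n^{-1},z,a$. We obtain a torsion-free, acyclic, virtually compact special group $A_0$. Sending $z$ and $a$ to $1$ defines a surjection $A_0\to Q$. As $Q$ is finitely presented, its kernel is normally generated by a finite set.

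Take a new letter $b$. Let $u_1,\dots,u_q\in A_0*\langle b\rangle$ list this finite set together with the elements $xbx^{-1}$ and $x^{-1}bx$, where $x$ runs through a finite generating set of $A_0$. Let $F_{q-1}$ be free of rank $q-1\geq1$, and put
\[
E=(A_0\times F_{q-1})*\langle b\rangle,\qquad F=F_{q-1}*\langle b\rangle\leq E .
\]
Since $A_0$ is acyclic, $F\to E$ is a homology isomorphism. So there are $y_j\in F$ for which the classes of $u_jy_j$ form a basis of $H_1(E)\cong\BZ^q$. Lemma \ref{lem-pad}, with $z\in F_{q-1}$, gives $v_j\in F$ such that $A=E/\langle\!\langle u_jy_jv_j\rangle\!\rangle$ is acyclic and virtually compact special.

The image $K$ of $F$ in $A$ contains the image of every $u_j$. Since $A_0$ centralizes $F_{q-1}$, it follows that $K$ is normal and that $A/K\cong Q$.
\end{proof}

\subsection{Labelled Thompson groups over a quotient}

\begin{prop}\label{prop-H}
Let $\pi\colon B\to Q$ be a surjection with finitely generated kernel $M$, where $B$ is finitely presented and $Q$ is of type $F_3$. Then
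\[
H=\{(\varphi,g)\in V(B)\mid \pi\circ\varphi\text{ is constant}\}
\]
is finitely presented.
\end{prop}

\begin{proof}
Let $\widehat H=C(\CC,M)\rtimes(V\times B)$, where $B$ acts by pointwise conjugation. The map $(\varphi,g,b)\mapsto(\varphi b,g)$ is a surjection $\widehat H\to H$ whose kernel is isomorphic to $M$. So it suffices to present $\widehat H$ finitely.

By Theorem \ref{thm-123}, the group $(M\rtimes B)*_B(V\times B)$ is finitely presented. Add the finitely many relations saying that $M$ commutes with the stabilizer of $[0]$ in $V$. For a nonempty proper clopen set $U$ and $m\in M$, the element $m_U=gmg^{-1}$ is then independent of the choice of $g\in V$ with $g[0]=U$. Next add the relations
\[
[m_{[00]},m'_{[01]}]=1,\qquad m_{[0]}=m_{[00]}m_{[01]}
\]
for generators $m,m'$ of $M$, and call the resulting group $H'$. These relations then hold for all $m,m'\in M$. Conjugating by $V$, we see that $m_U$ commutes with $m'_{U'}$ and that $m_{U\cup U'}=m_Um_{U'}$, whenever $U,U'$ are disjoint nonempty clopen sets with $U\cup U'\neq\CC$.

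Given $\varphi\in C(\CC,M)$, partition $\CC$ into at least three nonempty clopen sets $U_i$ on which $\varphi$ is constant, and form $\prod_i\varphi(U_i)_{U_i}\in H'$. This product is unchanged by refining the partition. It therefore defines a $(V\times B)$-equivariant homomorphism $C(\CC,M)\to H'$. The induced map $\widehat H\to H'$ is inverse to the evident map $H'\to\widehat H$.
\end{proof}

\subsection{Local data}
We now specify the structure to be placed at each branch point.

\begin{defn}\label{defn-datum}
A \emph{local datum} consists of:
\begin{itemize}
\item a group $L=L_0\times\langle\delta\rangle$, with $\delta$ of infinite order, and a free right $L$-set $\Phi$ of \emph{frames} whose set of \emph{directions} $\Omega=\Phi/L$ is infinite;
\item a group $\Lambda$ acting faithfully on $\Phi$ from the left, commuting with the right action;
\item frames $f_+,f_-$ in distinct directions $\omega_+,\omega_-$, and a subgroup $\Gamma_0=L\times\langle\tau\rangle$ of $\Lambda$, with $\tau$ of order $2$, such that $\ell f_\pm=f_\pm\ell$ for $\ell\in L$ and $\tau f_\pm=f_\mp$.
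\end{itemize}
Let $N$ be the stabilizer of $f_-$ in $\Lambda$. We require the following.
\begin{enumerate}[label=(L\arabic*)]
\item $\Lambda$ is transitive on ordered pairs of frames in distinct directions.
\item $N$ is acyclic.
\item $\Lambda$ and $L_0$ are finitely presented. There are $\kappa\in L_0$ and a finitely generated $N_1\leq N$ such that $N_1\leq\kappa N_1\kappa^{-1}$ and $N=\bigcup_{k\geq0}\kappa^kN_1\kappa^{-k}$.
\item If $J$ is a normal subgroup of $L_0$ whose left action on $\Phi/J$ is trivial, then $J=1$.
\end{enumerate}
\end{defn}

We write $N'=\tau N\tau$ for the stabilizer of $f_+$. Both $N$ and $N'$ are normalized by $L$.

\begin{thm}\label{thm-datum}
For every perfect group $Q$ of type $F_3$ there is a local datum with a homology isomorphism $\Lambda\to Q$.
\end{thm}

\begin{proof}
Take $\pi\colon A\to Q$ from Theorem \ref{thm-rips}. Choose an embedding $\iota$ of $A$ in the finitely presented group $P=\BZ^m\rtimes\GL_m(\BZ)$ of affine maps of $\BZ^m$. We use the self-similar structure of $P$, as in \cite{Sco84}. For $p\in P$ and $x\in\{0,1\}^m$, define $p*x\in\{0,1\}^m$ and $p|_x\in P$ by
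\[
p(x+2y)=p*x+2\,p|_x(y)\qquad(y\in\BZ^m).
\]
Then $*$ is an action, and $(pp')|_x=p|_{p'*x}\,p'|_x$. Suppose a subset of $P$ is closed under all the maps $p\mapsto p|_x$ and acts trivially on $\{0,1\}^m$. By induction its elements act trivially on $(\BZ/2^k)^m$ for every $k$, so they are trivial.

\emph{The group $\Lambda$.} With $\delta$ and $\kappa$ of infinite order, put
\[
B=A\times P\times\langle\delta\rangle,\qquad L_0=A\times P\times\langle\kappa\rangle,\qquad L=B\times\langle\kappa\rangle.
\]
Extend $\pi$ to $B$ through the projection to $A$. Its kernel $M=K\times P\times\langle\delta\rangle$ is finitely generated. Let $H$ be the group of Proposition \ref{prop-H}, and let $\Omega\subset\CC$ be the set of eventually zero sequences.

Define $\Lambda$ to be the group of pairs $(\varphi,g)$, multiplied by \eqref{eq-product}, where $g\in V$ and $\varphi\colon\Omega\to B$ is obtained as follows. Start with a locally constant $\bar\varphi\colon\CC\to B$ such that $\pi\circ\bar\varphi$ is constant, restrict it to $\Omega$, and change its $A$-coordinate arbitrarily at finitely many points. The function $\bar\varphi$ is determined by $\varphi$, so
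\[
\Lambda=\Big(\bigoplus\nolimits_\Omega A\Big)\rtimes H .
\]
The map $\Lambda\to Q$ recording the value of $\pi\circ\bar\varphi$ is surjective. Its kernel is $\Lambda_0=(\bigoplus_\Omega A)\rtimes V(M)$, which is finitely generated, and is acyclic by Theorem \ref{thm-PW}. So $\Lambda\to Q$ is a homology isomorphism.

\emph{Frames.} If $g\in V$ is given near $\omega$ by $u\eta\mapsto v\eta$, let $\partial(g,\omega)=|v|-|u|$. This is a cocycle. An element $g$ fixing $\omega$ is the identity near $\omega$ exactly when $\partial(g,\omega)=0$. Let $\Lambda$ act on $\Phi=\Omega\times L$ by
\[
(\varphi,g)(\omega,\ell)=\big(g\omega,\ \varphi(g\omega)\,\kappa^{\partial(g,\omega)}\,\ell\big).
\]
This action is faithful. Put $\omega_+=000\cdots$, $\omega_-=0100\cdots$ and $f_\pm=(\omega_\pm,1)$. We embed $\Gamma_0$ in $\Lambda$ as follows.
\begin{itemize}
\item $\tau$ is the element of $V$ exchanging $00\eta$ and $01\eta$.
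\item $\kappa$ is the element of $V$ that is the identity on $[1]$ and is given, for $u\in\{00,01\}$, by $u0\eta\mapsto u00\eta$, $u10\eta\mapsto u01\eta$ and $u11\eta\mapsto u1\eta$.
\item $\delta$ is the constant function $\delta$.
\item $a\in A$ is the function equal to $(a,\iota(a))\in A\times P$ on $[10]$ and to $(a,1)$ elsewhere.
\item $p\in P$ is $(\varphi_p,g_p)$. Here $g_p$ is the identity off $[11]$ and sends $11x\eta$ to $11(p*x)\eta$ for $x\in\{0,1\}^m$. The $P$-valued function $\varphi_p$ equals $p$ on $[0]$, $1$ on $[10]$, and $p|_x$ on $[11(p*x)]$.
\end{itemize}
These five homomorphisms have pairwise commuting images, and $\ell f_\pm=f_\pm\ell$ and $\tau f_\pm=f_\mp$. In particular the resulting map $\Gamma_0\to\Lambda$ is injective.

\emph{Condition} (L1). An element of $V$ can carry any two distinct points of $\Omega$ to $\omega_+,\omega_-$ with prescribed values of $\partial$. The values of $\varphi$ at two points can also be prescribed. For the coordinates in $P\times\langle\delta\rangle$ we use a locally constant function, and for those in $A$ a finitely supported one.

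\emph{Conditions} (L2) \emph{and} (L3). The group $N$ consists of the pairs with $\varphi(\omega_-)=1$ and with $g$ the identity near $\omega_-$. For $k\geq1$ let $U_k=[010^k]$. Let $N_k\leq N$ consist of the pairs for which $g$ is the identity on $U_k$ and $\varphi$ is constant on $(\Omega\cap U_k)\setminus\{\omega_-\}$. Then $N$ is the increasing union of the $N_k$, and $\kappa N_k\kappa^{-1}=N_{k+1}$.

The constant value of $\varphi$ just mentioned lies in $A$, because only the $A$-coordinate can jump at $\omega_-$. It defines a surjection $N_k\to A$. The kernel consists of the elements of $\Lambda_0$ supported in $\CC\setminus U_k$, and so is isomorphic to $\Lambda_0$. Thus $N_k$ is finitely generated and acyclic, and $N$ is acyclic.

The stabilizer of $\omega_-$ in $\Lambda$ is $NL=\langle N_1,L\rangle$, which is finitely generated. It maps onto the stabilizer of $\omega_-$ in $H$. By Proposition \ref{prop-H} and Lemma \ref{lem-wreath}, $\Lambda$ is finitely presented.

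\emph{Condition} (L4). Let $J$ be as in (L4), and let $j=(a,p,\kappa^k)\in J$. Then $j$ fixes every direction, so $k=0$ and $p$ acts trivially on $\{0,1\}^m$. All values of the function part of $j$ lie in $J$. In particular $(a,p|_x,1)\in J$ for all $x$, so the projection of $J$ to $P$ is trivial by the first paragraph. Finally $(a,\iota(a),1)\in J$, which forces $\iota(a)=1$ and $a=1$.
\end{proof}

\section{Piecewise rigid automorphisms of a tree}\label{sec-model}

From now on we fix a local datum. The tree we have in mind is made from a dyadic line by attaching, at each of its points, one ray for every direction other than $\omega_\pm$, and repeating the process along all the new rays. To keep track of local actions, we replace each point by a copy of $\Lambda$.

\subsection{Charts}
Put $D=\BZ[1/2]$ and $D_+=D\cap(0,\infty)$. All intervals are taken in $D$. Let $\Gamma_0$ act on $D$ so that $\delta$ multiplies by $2$, $\tau$ multiplies by $-1$, and $L_0$ acts trivially. Put
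\[
\Gamma=D\rtimes\Gamma_0,
\]
and write $t_x\in\Gamma$ for translation by $x$. The group $\Gamma$ is the product of $L_0$ and a finite extension of the Baumslag--Solitar group $BS(1,2)$, so it is finitely presented.

A \emph{decorated set} is a set with a free right $\Lambda$-action. Its orbits are called \emph{vertices}, and maps of decorated sets are required to be equivariant. The \emph{frames at a vertex} $v$ are the elements $yf$ of the right $L$-set $v\times_\Lambda\Phi$, where $y\in v$ and $f\in\Phi$. Their $L$-orbits are the \emph{directions at $v$}.

Let $\Phi^\circ\subset\Phi$ be the set of frames in directions other than $\omega_\pm$. Define decorated sets with commuting left $\Gamma_0$-actions by $Z_0=\Lambda$ and $Z_{n+1}=\Lambda\sqcup\big(\Phi^\circ\times_L(D_+\times Z_n)\big)$. Here $L$ acts diagonally on $D_+\times Z_n$, and $\Gamma_0$ acts on $Z_{n+1}$ through its left actions on $\Lambda$ and $\Phi^\circ$. Their increasing union $Z$ satisfies
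\[
Z=\Lambda\sqcup\big(\Phi^\circ\times_L(D_+\times Z)\big).
\]
The vertices of $Z$ form a rooted tree on which $\Gamma_0$ acts. Its root is $\Lambda$, and the subtrees starting at the children of the root are the copies $[f,(x,Z)]$ of $Z$. Finally, put
\[
Y=D\times Z,\qquad t_x\gamma\cdot(x',z)=(x+\gamma x',\gamma z)\quad(\gamma\in\Gamma_0).
\]
This is a faithful action of $\Gamma$ on the decorated set $Y$.

\begin{defn}
A \emph{chart} $\fc$ is one of the following.

(a) An isomorphism $p\colon D\times Z\to Y$, up to precomposition with $\Gamma$. We call this a \emph{line chart}. Its only \emph{piece} is $Y$, and we put $T_\fc=\emptyset$.

(b) A nonempty finite set $T_\fc$ of vertices of $Y$, together with a length $x_f\in D_+\cup\{\infty\}$ and an injection $p_f\colon(0,x_f)\times Z\to Y$ for each frame $f$ at each vertex of $T_\fc$. These must satisfy three conditions.
\begin{enumerate}[label=(C\arabic*)]
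\item $p_{f\ell}=p_f\circ\ell$ for $\ell\in L$. So the image of $p_f$ depends only on the direction of $f$. It is called a \emph{piece}: a \emph{ray} if $x_f=\infty$, and an \emph{edge} otherwise.
\item If $x_f<\infty$, there is a frame $f'$ at another vertex of $T_\fc$ with $p_{f'}=p_f\circ t_{x_f}\tau$. Except for such pairs, the pieces in distinct directions are disjoint. The union of the pieces is the complement of the vertices in $T_\fc$.
\item The edges join the vertices of $T_\fc$ into a tree.
\end{enumerate}
\end{defn}

Equalities of maps here include equality of their domains. A \emph{parametrization} of a piece is a map $q\colon I\times Z\to Y$ obtained from $p$ or $p_f$ by precomposing with an element of $\Gamma$. The vertices $q(\{x\}\times\Lambda)$ are called \emph{axial}. Through the parametrizations, the vertices outside $T_\fc$ form a rooted forest $W(\fc)$ whose roots are the axial vertices.

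\subsection{Expansion and contraction}
Let $v$ be an axial vertex of $\fc$. Choose a parametrization $q\colon I\times Z\to Y$ of its piece with $v=q(\{0\}\times\Lambda)$, and put $y=q(0,1)$. The \emph{expansion} $\fc+v$ has vertex set $T_\fc\cup\{v\}$. Its maps at $v$ are determined by (C1) and
\begin{equation}\label{eq-expand}
\begin{aligned}
p_{yf_+}(x,z)&=q(x,z),\qquad p_{yf_-}(x,z)=q(-x,\tau z),\\
p_{yf}(x,z)&=q\big(0,[f,(x,z)]\big)\qquad(f\in\Phi^\circ),
\end{aligned}
\end{equation}
for those $x>0$ for which the right side is defined. The old maps $p_f$ onto the piece containing $v$ are restricted to the interval before $v$, and all other maps are unchanged. The map $q$ is unique up to precomposition with $\gamma\in\Gamma_0$, which replaces $y$ by $y\gamma$. Because $\ell f_\pm=f_\pm\ell$ and $\tau f_\pm=f_\mp$, this does not change $\fc+v$.

Write $\fc\leq\fc'$ if $\fc'$ is obtained from $\fc$ by finitely many expansions.

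\begin{lem}\label{lem-up}
The charts above $\fc$ correspond bijectively to the finite subsets $S\subset W(\fc)$ that are closed under taking ancestors. Writing $\fc+S$ for the chart corresponding to $S$, we have $\fc+S\leq\fc+S'$ if and only if $S\subset S'$. The forest $W(\fc+S)$ is obtained from $W(\fc)$ by deleting $S$.
\end{lem}

\begin{proof}
By \eqref{eq-expand}, the forest $W(\fc+v)$ is $W(\fc)$ with the root $v$ deleted. Expansions at two distinct axial vertices commute, since in either order the maps are those of \eqref{eq-expand}, restricted if necessary to stop at the other vertex. Any two orderings of $S$ in which ancestors come first differ by exchanges of adjacent incomparable vertices. So the result of expanding depends only on $S$.
\end{proof}

We now reverse the operation. For $v\in T_\fc$, call $y\in v$ a \emph{straightening} if every edge at $v$ lies in one of the directions $y\omega_+,y\omega_-$. Put $R(\fc,v)=\{\fd\mid\fd+v=\fc\}$.

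\begin{lem}\label{lem-down}
The set $R(\fc,v)$ is naturally identified with the set of straightenings at $v$ modulo $\Gamma_0$. It is nonempty if and only if $v$ has valence at most $2$ in the tree $T_\fc$.
\end{lem}

\begin{proof}
An element of $R(\fc,v)$ determines the coset $y\Gamma_0$ in \eqref{eq-expand}, and this $y$ is a straightening. Conversely, given a straightening $y$, the formulas \eqref{eq-expand} and $q(0,\lambda)=y\lambda$ define an injection
\[
q\colon(-x_{yf_-},x_{yf_+})\times Z\to Y.
\]
Replace $v$ and all the pieces at $v$ by the single piece parametrized by $q$. By (C2), the maps at the far end of an edge at $v$ extend uniquely to parametrizations of the new piece. If there is no edge at $v$, then $q$ is a line chart. In either case we get the unique element of $R(\fc,v)$ with coset $y\Gamma_0$. The last assertion follows from (L1).
\end{proof}

We call the passage from $\fc$ to an element of $R(\fc,v)$ a \emph{contraction} at $v$. It leaves the rays at all other vertices of $T_\fc$ unchanged.

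\subsection{The group}
By Lemma \ref{lem-up}, having a common upper bound is an equivalence relation on charts. Let $\fl$ be the line chart given by the identity of $Y$, and let $\CP$ be its equivalence class. It is closed under expansion and contraction. It is also directed, so $|\CP|$ is contractible.

\begin{defn}
The \emph{group of the local datum} is the group $G$ of automorphisms of the decorated set $Y$ that preserve $\CP$.
\end{defn}

An automorphism belongs to $G$ as soon as it sends one chart of $\CP$ into $\CP$. Hence $G$ is transitive on the line charts in $\CP$, and the stabilizer of $\fl$ is $\Gamma$.

Put $o_x=\{x\}\times\Lambda$ and $\fs=\fl+o_0$. The chart $\fs$ identifies $Y$ with $\Lambda\sqcup\big(\Phi\times_L(D_+\times Z)\big)$, on which $\Lambda$ acts from the left. An automorphism preserving $\fs$ is determined by its restriction to $o_0$. So the stabilizer of $\fs$ is $\Lambda$, and $\Lambda\cap\Gamma=\Gamma_0$. Every chart with one vertex is an expansion of a line chart, and $\Gamma$ is transitive on the expansions of $\fl$ at one vertex.

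Let $X_k\subset|\CP|$ be the subcomplex spanned by the charts with at most $k$ vertices. We have shown:

\begin{lem}\label{lem-graph}
The complex $X_1$ is the coset graph with vertices $G/\Lambda\sqcup G/\Gamma$ and edges $G/\Gamma_0$.
\end{lem}

\subsection{Descending links}
The complex $X_k$ is obtained from $X_{k-1}$ by coning off $|\CP_{<\fc}|$ for each chart $\fc$ with $k$ vertices. Call $\fd<\fc$ \emph{elementary} if $\fc=\fd+S$ for a set $S$ of axial vertices of $\fd$. Let $\Lk(\fc)$ be the join of the nonempty discrete sets $R(\fc,v)$, for $v\in T_\fc$.

\begin{prop}\label{prop-link}
The elementary charts below $\fc$ span a subcomplex which is $G_\fc$-equivariantly isomorphic to the barycentric subdivision of $\Lk(\fc)$. Its inclusion in $|\CP_{<\fc}|$ is a homotopy equivalence.
\end{prop}

\begin{proof}
For $\fd<\fc$, write $\fc=\fd+S$, and let $S_{\max}$ be the set of elements of $S$ with no proper descendant in $S$. Then $r(\fd)=\fd+(S\setminus S_{\max})$ is elementary, and $r$ fixes the elementary charts. If $\fd\leq\fd'<\fc$ and $\fc=\fd'+S'$, then $S'_{\max}=S'\cap S_{\max}$ by Lemma \ref{lem-up}. So $r$ preserves order. Since $\fd\leq r(\fd)$, the second assertion follows.

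To an elementary $\fd$ assign the simplex $\{\fd+(S\setminus\{v\})\mid v\in S\}$ of $\Lk(\fc)$. The elementary charts above $\fd$ correspond to its faces. The simplex records the straightenings that $\fd$ induces at the vertices of $S$. We recover $\fd$ by contracting these vertices one at a time, so the assignment is injective.

Conversely, suppose we are given straightenings $y_v$ at the vertices of a nonempty set $S\subset T_\fc$. Contract these vertices one at a time. When we reach $v$, its rays in $\fc$ are still rays and contain no vertex of $T_\fc$. So $y_v$ is still a straightening. Moreover, a piece at $v$ containing a previously contracted vertex lies in a direction $y_v\omega_\pm$, and its axial vertices remain axial. At the end, every vertex of $S$ is axial and has the prescribed straightening. Thus the assignment is surjective.
\end{proof}

Suppose now that $\fc$ has at least two vertices and that $v$ is a leaf of $T_\fc$. Let $N_v$ be the group of automorphisms of the right $\Lambda$-set $v$ that fix the frames in the direction of its edge. It is isomorphic to $N$ by (L1). Extend $n\in N_v$ to $Y$ by $p_f(x,z)\mapsto p_{nf}(x,z)$ on the rays at $v$, and by the identity elsewhere. This makes $N_v$ a subgroup of $G_\fc$.

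\begin{lem}\label{lem-leaf}
The group $N_v$ acts freely and transitively on $R(\fc,v)$, and trivially on $R(\fc,u)$ for $u\neq v$. The groups $N_v$ for the various leaves generate their direct product, which is normal in $G_\fc$.
\end{lem}

\begin{proof}
Fix a frame $f$ in the direction of the edge at $v$. Each $\Gamma_0$-coset of straightenings at $v$ contains exactly one $y$ with $yf_-=f$, and $N_v$ permutes these $y$ freely and transitively. It fixes every other vertex of $T_\fc$ pointwise. The groups $N_v$ have disjoint supports and are permuted by conjugation in $G_\fc$.
\end{proof}

\section{Homology, finite presentation and simplicity}\label{sec-main}

\subsection{Homology}

\begin{thm}\label{thm-homology}
The inclusion $\Lambda\to G$ is a homology isomorphism.
\end{thm}

\begin{proof}
Write $H^G_*$ for the homology of the Borel construction. Since $|\CP|$ is contractible, $H^G_*(|\CP|)=H_*(G)$. We first show that $H^G_*(X_k,X_{k-1})=0$ for $k\geq2$.

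Let $\fc$ have $k$ vertices, of which $m$ have valence at most $2$. The reduced homology of the join $\Lk(\fc)$ is concentrated in degree $m-1$, where it equals
\[
I_\fc=\bigotimes_u\ker\big(\BZ[R(\fc,u)]\to\BZ\big),
\]
with $u$ running over those $m$ vertices. By Proposition \ref{prop-link}, the group $H^G_i(X_k,X_{k-1})$ is the direct sum of the groups $H_{i-m}(G_\fc;I_\fc)$, over representatives $\fc$ of the orbits of charts with $k$ vertices.

Choose a leaf $v$ of $T_\fc$. By Lemma \ref{lem-leaf}, as an $N_v$-module $I_\fc$ is a direct sum of copies of the augmentation ideal. Thus $H_*(N_v;I_\fc)=0$, by (L2) and \eqref{eq-aug}. The group $N_v$ is normal in a normal subgroup of $G_\fc$. Two applications of the Lyndon--Hochschild--Serre spectral sequence give $H_*(G_\fc;I_\fc)=0$.

It follows that $H^G_*(X_1)\to H_*(G)$ is an isomorphism. By Lemma \ref{lem-graph}, the Borel construction of $X_1$ is the homotopy pushout of
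\[
B\Lambda\longleftarrow B\Gamma_0\longrightarrow B\Gamma .
\]
It remains to show that $\Gamma_0\to\Gamma$ is a homology isomorphism. We have $H_1(D)=D$ and $H_i(D)=0$ for $i\geq2$. The central element $\delta\in\Gamma_0$ acts on the module $D$ by multiplication by $2$, and it induces the identity on $H_*(\Gamma_0;D)$. Hence $H_*(\Gamma_0;D)=0$. So $\Gamma\to\Gamma_0$ is a homology isomorphism, and therefore so is its section.
\end{proof}

\subsection{Finite presentation}
Put $\Pi=\Lambda*_{\Gamma_0}\Gamma$, and write $N(x)=t_xNt_x^{-1}$.

\begin{prop}\label{prop-pres}
The map $\Pi\to G$ is surjective. Its kernel is normally generated by the subgroups $[N',N(x)]$ for $x\in D_+$.
\end{prop}

\begin{proof}
A tree with at least three vertices has at least three vertices of valence at most $2$. A join of at least three nonempty sets is simply connected. Since $|\CP|$ is contractible, Proposition \ref{prop-link} shows that $X_2$ is connected and simply connected. For a chart with two vertices, $\Lk(\fc)$ is a connected graph. So $X_1$ is connected, and $\Pi\to G$ is surjective by Lemma \ref{lem-graph}. Moreover, $\pi_1(X_1)$ is normally generated by the loops in the subdivided graphs $\Lk(\fc)\subset X_1$, where $\fc$ has two vertices.

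An edge of such a graph is a line chart in which both vertices of $\fc$ are axial. So, up to the action of $G$, we have $\fc=\fl+\{o_0,o_x\}$ for some $x\in D_+$. The two groups of Lemma \ref{lem-leaf} are then $N'$ and $N(x)$, and they commute in $G$.

Let $\widehat G$ be the quotient of $\Pi$ by the stated relations, so that we have a surjection $\widehat G\to G$. The coset graph $\widehat X$ of $\widehat G$ with respect to $\Lambda,\Gamma,\Gamma_0$ is a connected regular cover of $X_1$, with deck group $\ker(\widehat G\to G)$. By Lemma \ref{lem-leaf}, the subdivided graph $\Lk(\fc)$ is the union of the translates of the path $\fs>\fl<t_x\fs$ under $N'\times N(x)$. The three vertices of this path have stabilizers $N'$, $1$ and $N(x)$ in that group. The group $N'\times N(x)$ lifts to $\widehat G$, and its two factors fix the respective endpoints of the lifted path. Hence $\Lk(\fc)$ lifts to $\widehat X$, and so do its translates. The cover is therefore trivial, and $\widehat G=G$.
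\end{proof}

\begin{thm}\label{thm-fp}
The group $G$ is finitely presented.
\end{thm}

\begin{proof}
The group $\Pi$ is finitely presented by (L3). Let $\Pi_1$ be its quotient by the finitely many relations saying that $\tau N_1\tau$ commutes with $t_1N_1t_1^{-1}$. Let $\Sigma$ be the set of $x\in D_+$ such that $N'$ and $N(x)$ commute in $\Pi_1$. By Proposition \ref{prop-pres}, it suffices to prove that $\Sigma=D_+$.

The element $\kappa$ commutes with $\tau$ and $t_1$. Conjugating the imposed relations by its powers and using (L3), we get $1\in\Sigma$. Conjugation by $\delta$ preserves $N'$ and sends $N(x)$ to $N(2x)$. So $\Sigma$ contains $2^i$ for all $i\in\BZ$.

By (L1) there is $\beta\in\Lambda$ with $\beta f_-=f_-$ and $\beta f_+=f_+\delta$. Thus $\beta\in N$, and $\beta=\delta\nu$ with $\nu\in N'$. Let $x,y\in\Sigma$. The element $b=t_x\beta t_x^{-1}$ lies in $N(x)$, so it centralizes $N'$. Since $\nu$ centralizes $N(y)$, we also have
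\[
b\,N(x+y)\,b^{-1}=t_x\delta\nu\,N(y)\,\nu^{-1}\delta^{-1}t_x^{-1}=N(x+2y).
\]
So $x+y\in\Sigma$ if and only if $x+2y\in\Sigma$. In particular, for $x\in\Sigma$, whether $x+2^i$ lies in $\Sigma$ is independent of $i\in\BZ$.

We finish by induction on the number of nonzero binary digits. A number with $n\geq2$ such digits has the form $x+2^i$, where $x$ has $n-1$. If $2^j$ is the lowest nonzero digit of $x$, then $x+2^j$ has at most $n-1$ nonzero digits. So $x$ and $x+2^j$ lie in $\Sigma$, and hence so does $x+2^i$.
\end{proof}

\subsection{Simplicity}

\begin{lem}\label{lem-faithful}
The group $G$ acts faithfully on the set of vertices of $Y$.
\end{lem}

\begin{proof}
Let $J$ be the kernel of the action of $L$ on the vertices of $D_+\times Z$. It is a normal subgroup of $L$ contained in $L_0$, and it fixes all vertices of $Z$. By the recursive description of $Z$, for $j\in J$ and $f\in\Phi^\circ$ we have $jf\in fJ$. The same holds for frames in the directions $\omega_\pm$, since $J$ is normal. So $J=1$ by (L4).

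Suppose $g\in G$ fixes every vertex. Choose a common upper bound $\fc$ of $\fs$ and $g\fs$. Then $\fc=\fs+S=g\fs+S$ for the same set $S$, and $g\fc=g\fs+gS=\fc$. Let $f$ be a frame at a vertex of $T_\fc$. Since $g$ preserves the image of $p_f$, we have $gf=f\ell$ for some $\ell\in L$, and $g\circ p_f=p_f\circ\ell$. Thus $\ell$ fixes all vertices of $(0,x_f)\times Z$. This implies $\ell\in L_0$, and then $\ell\in J=1$. So $g$ is the identity on every piece and fixes every frame at $T_\fc$. As $\Lambda$ acts faithfully on $\Phi$, we conclude that $g=1$.
\end{proof}

\begin{thm}\label{thm-simple}
The group $G$ is simple.
\end{thm}

\begin{proof}
We use the standard double commutator argument. By a \emph{ray} we mean a ray of some chart in $\CP$. The group $G$ is transitive on rays. Indeed, by contracting leaves we can make a given ray into a ray of a chart with one vertex. Now $G$ is transitive on these charts, and $\Lambda$ is transitive on $\Omega$.

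Let $\Delta$ be a normal subgroup of $G$, and let $1\neq g\in\Delta$. By Lemma \ref{lem-faithful}, $g$ moves some vertex $v$. Choose $\fc\in\CP$ with $v\in T_\fc$, and a common upper bound $\fc'$ of $\fc$ and $g\fc$. All but finitely many rays of $\fc$ and of $g\fc$ remain rays of $\fc'$. Since $\Omega$ is infinite, there is a ray $U$ of $\fc'$ at $v$ such that $gU$ is a ray of $\fc'$ at $gv$. Hence $U\cap gU=\emptyset$.

For $a,b\in G$ supported in $U$, we have $[a,b]=[[a,g],b]\in\Delta$. By transitivity, $\Delta$ contains the commutator of any two elements supported in a common ray. The group $N$ is perfect by (L2), and it is supported in the ray $(-1,\infty)\times Z$ of $t_{-1}\fs$. So $N\leq\Delta$.

Thus $\Delta\cap\Lambda$ contains the stabilizer of every frame. By (L1) it is transitive on frames, since the stabilizer of a frame in a third direction moves any given frame to any other. Therefore $\Lambda\leq\Delta$. Finally $t_x=[\delta,t_x]\in\Delta$, so $\Gamma\leq\Delta$. Proposition \ref{prop-pres} now gives $\Delta=G$.
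\end{proof}

\subsection{The realization theorem}

\begin{thm}\label{thm-main}
Let $Q$ be a perfect group of type $F_3$. There are an infinite finitely presented simple group $G$, a subgroup $\Lambda\leq G$, and homology isomorphisms
\[
Q\longleftarrow\Lambda\longrightarrow G .
\]
In particular $BG^+\simeq BQ^+$. Consequently, for every finite simply connected CW complex $X$ there are a finitely presented simple group $G$ and a homology isomorphism $BG\to X$.
\end{thm}

\begin{proof}
Take the local datum of Theorem \ref{thm-datum}, and let $G$ be its group. It is infinite because it contains $\Gamma$. Theorems \ref{thm-homology}, \ref{thm-fp} and \ref{thm-simple} give the first assertion. All three groups are perfect, so their plus constructions are simply connected. By Whitehead's theorem, the maps $BQ^+\leftarrow B\Lambda^+\to BG^+$ are homotopy equivalences.

Given $X$, the finite form of the Kan--Thurston theorem \cite{BDH80,Mau81} provides a finite aspherical complex $BQ$ and a homology isomorphism $BQ\to X$. Then $Q$ is perfect and of type $F_3$, and $BQ^+\simeq X$. The composite $BG\to BG^+\simeq X$ is the required map.
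\end{proof}

\end{document}
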